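\documentclass[12pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\GV}{GV}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cac}{C^{1+\mathrm{ac}}}

\title{Chords, Laminations, and the Topological Invariance of the Godbillon--Vey Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
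We prove that the Godbillon--Vey class of a codimension-one $C^2$ foliation is a topological invariant: it is preserved by every homeomorphism which takes leaves to leaves. The theorem holds as soon as the holonomy has absolutely continuous derivative. It follows that topologically conjugate $C^2$ actions of a group on the circle have the same Bott--Thurston class. We pass from the points of a transversal to its chords and study nested families of chords shrinking to a point.
\end{abstract}

\section{Introduction}
\label{sec:intro}

All foliations in this paper have codimension one. The manifolds need not be compact or orientable. Two foliations are \emph{topologically conjugate} if some homeomorphism takes the leaves of the first to the leaves of the second. Suppose that a smooth foliation $\cF$ of $M$ is defined by a $1$-form $\theta$, and write $d\theta=\eta\wedge\theta$. Godbillon and Vey \cite{GV} observed that the class of $\eta\wedge d\eta$ in $H^3(M;\RR)$ depends only on $\cF$. This class, denoted $\GV(\cF)$, is defined for all foliations of class $C^2$. Thurston \cite{Thurston72} showed that it can vary continuously.

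The definition uses two derivatives of the holonomy. It is an old problem whether the class nevertheless depends only on the topology of the foliation; see \cite{Ghys87,Ghys89,Hurder}. Raby \cite{Raby} proved invariance under $C^1$ conjugacies (see also Ghys--Tsuboi \cite{GT}), and Hurder and Katok \cite{HK} treated absolutely continuous conjugacies. To our knowledge, no general result was available for singular conjugacies. These are common: the boundary map between two different points of the Teichm\"uller space of a closed surface is an example.

There was also evidence on the negative side. Ghys \cite{Ghys87} extended the class to foliations which are piecewise $C^2$, and Hurder and Katok \cite{HK} extended it to foliations of class $C^{1+\alpha}$ with $\alpha>1/2$. Neither extension is a topological invariant. We show that the original class is.

\begin{mainthm}
Let $\cF$ and $\cF'$ be codimension-one foliations of manifolds $M$ and $M'$ which are transversely of class $C^2$, or more generally of class $\Cac$. If a homeomorphism $h\colon M\to M'$ takes the leaves of $\cF$ to the leaves of $\cF'$, then
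\[
h^*\GV(\cF')=\GV(\cF)\quad\text{in } H^3(M;\RR).
\]
\end{mainthm}

Here $\Cac$ means $C^1$ with absolutely continuous derivative. Nothing is assumed about the modulus of continuity of $h$ or about the dynamics of $\cF$.

For a group acting on the circle, the corresponding invariant is the \emph{Bott--Thurston class}, the pull-back of the cocycle $(f,g)\mapsto\int_{S^1}\log (f\circ g)'\,d\log g'$.

\begin{maincor}
Two actions of a group $G$ on $S^1$ by orientation-preserving $C^2$ diffeomorphisms which are conjugate by an orientation-preserving homeomorphism have the same Bott--Thurston class in $H^2(G;\RR)$.
\end{maincor}

Our approach has a point in common with Baik's characterization of Fuchsian groups \cite{Baik}. He studies a group of circle homeomorphisms through its action on the space of chords, where a homeomorphism, however wild, has to respect linking and nesting. He then extracts the dynamics from nested leaves of laminations which shrink to a point, either from both sides (rainbows) or with one endpoint fixed (at the cusps).

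We also study nested chords, though we use none of his theorems. A general holonomy pseudogroup preserves no single lamination of the kind he considers. It does preserve two families of laminations, consisting of the chords with a given first endpoint and of the chords with a given second endpoint. We call them \emph{fans}. From the conjugacy we define a \emph{size} for every chord, which increases under nesting, and a measure on the space of chords. A change of charts alters this measure by two terms, and each of them telescopes along one family of fans. This is why the singularity of $h$ does not enter the estimates. A further lamination, formed by the points where the size is attained, controls the error terms when the second derivatives are merely integrable.

Two sources should be mentioned. The size is defined by touching the graph of the conjugacy with graphs of M\"obius maps, a device from Thurston's proof of the earthquake theorem \cite{Thurston86} and from its interpretation by Mess \cite{Mess}. When the conjugacy is the identity, our measure is a multiple of the Liouville measure, whose almost invariance under diffeomorphisms was exploited by Navas \cite{Navas}.

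Section~\ref{sec:setup} recalls the cocycle description of $\GV$ and reduces the problem to showing that one explicit cocycle is a limit of coboundaries. Section~\ref{sec:size} introduces the size of a chord. The main computation is in Section~\ref{sec:compare}, and the theorems are deduced in Section~\ref{sec:proof}.

\section{Definitions and Set-up}
\label{sec:setup}

A foliation $\cF$ of $M$ is described by flow boxes $U_\alpha$ with transverse coordinates $x_\alpha\colon U_\alpha\to\RR$. Near each point of $U_\alpha\cap U_\beta$ we have $x_\beta=s\circ x_\alpha$ for a local homeomorphism $s$ of $\RR$. The atlas is \emph{transversely $\Cac$} if every such $s$ is a $C^1$ diffeomorphism with absolutely continuous derivative. In this case we put
\[
L_{\alpha\beta}=\log|s'|\circ x_\alpha ,\qquad\text{so that}\qquad L_{\alpha\beta}+L_{\beta\gamma}=L_{\alpha\gamma}.
\]

Let $\cC$ be the sheaf of continuous functions on $M$ which are locally constant along the leaves. Let $\cD=\cC/\RR$, and write $d\colon\cC\to\cD$ for the quotient map. A section of $\cD$ is integrated along a path by adding up the increments of local primitives. A finite signed measure without atoms on the transversal of a flow box gives a section of $\cD$ through its distribution function. Thus $f\,dg$ makes sense for sections $f,g$ of $\cC$ when $g$ locally has bounded variation on transversals. If both do, then $d(fg)=f\,dg+g\,df$.

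The exact sequence $0\to\RR\to\cC\to\cD\to0$ has a connecting homomorphism
\[
\partial\colon H^2(M;\cD)\to H^3(M;\RR).
\]
The sheaves and the map $\partial$ depend only on the underlying topological foliation. We use \v{C}ech cochains, not assumed to be alternating, and denote their coboundary by $\delta$.

\begin{defn}
The \emph{Godbillon--Vey class} of a transversely $\Cac$ atlas is
\[
\GV=\partial\,[\,L_{\beta\gamma}\,dL_{\alpha\beta}\,].
\]
\end{defn}

This is the Bott--Thurston description of the class \cite{Bott}. It agrees with the classical one up to a universal sign, as we briefly recall. In the smooth co-oriented case write $\theta=e^{\lambda_\alpha}dx_\alpha$. Then $\lambda_\alpha-\lambda_\beta=L_{\alpha\beta}$, and $\zeta_\alpha=\eta-d\lambda_\alpha$ is a multiple of $dx_\alpha$. The passage from de Rham to \v{C}ech cohomology is given by
\begin{gather*}
\eta\wedge d\eta=d(\lambda_\alpha\,d\eta),\qquad
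(\lambda_\alpha-\lambda_\beta)\,d\eta=d(L_{\alpha\beta}\zeta_\alpha),\\
L_{\beta\gamma}\zeta_\beta-L_{\alpha\gamma}\zeta_\alpha+L_{\alpha\beta}\zeta_\alpha=L_{\beta\gamma}\,dL_{\alpha\beta}.
\end{gather*}

A conjugacy lets us regard two foliations as one topological foliation with two atlases. After a common refinement, each $U_\alpha$ carries a transverse coordinate $x_\alpha$ from the first atlas and a transverse coordinate $y_\alpha$ from the second. We write $L_{\alpha\beta}$ and $\GV_x$ for the cocycle and the class of the first atlas, and $\tL_{\alpha\beta}$ and $\GV_y$ for those of the second. The difference of the two classes factors like a difference of squares.

\begin{lem}
\label{lem:squares}
The cocycle
\[
c_{\alpha\beta\gamma}=(L_{\beta\gamma}+\tL_{\beta\gamma})\,d(L_{\alpha\beta}-\tL_{\alpha\beta})
\]
satisfies $\partial[c]=\GV_x-\GV_y$.
\end{lem}

\begin{proof}
Put $\sigma_{\alpha\beta}=L_{\alpha\beta}\,d\tL_{\alpha\beta}$. Then $(\delta\sigma)_{\alpha\beta\gamma}=-L_{\alpha\beta}\,d\tL_{\beta\gamma}-L_{\beta\gamma}\,d\tL_{\alpha\beta}$. Hence the mixed terms of $c$ are
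\[
\tL_{\beta\gamma}\,dL_{\alpha\beta}-L_{\beta\gamma}\,d\tL_{\alpha\beta}
=d(L_{\alpha\beta}\tL_{\beta\gamma})+(\delta\sigma)_{\alpha\beta\gamma}.
\]
The cup product $L_{\alpha\beta}\tL_{\beta\gamma}$ is a cocycle with values in $\cC$. So $\partial$ kills both terms on the right.
\end{proof}

We will not write $c$ as a coboundary, but only as a limit of coboundaries. This is enough.

\begin{lem}
\label{lem:limit}
Let $(V_\alpha)$ be a finite family of open subsets of $M$, and let $c$ be a $2$-cocycle of this family with values in $\cD$. Suppose there are coboundaries $c^\eps$ such that, as $\eps\to0$, the integral of $c^\eps_{\alpha\beta\gamma}$ along each path in $V_\alpha\cap V_\beta\cap V_\gamma$ tends to that of $c_{\alpha\beta\gamma}$. Then $\partial[c]$ vanishes on every $3$-cycle in $\bigcup V_\alpha$.
\end{lem}

\begin{proof}
Represent the homology class of the cycle as $f_*z$, where $z$ is a simplicial cycle in a finite complex $K$ and $f\colon K\to\bigcup V_\alpha$ is continuous. Subdivide $K$ so that $f$ maps the open star of each vertex into one of the $V_\alpha$. Choose such an index for each vertex, and order the vertices.

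The open star of a $2$-simplex is contractible. On it, the pull-back of the corresponding component of $c$ therefore has a unique primitive which vanishes at the barycenter. These primitives form a cochain $F$. Its coboundary $\delta F$ is constant on the open star of each $3$-simplex, and this simplicial cocycle represents $f^*\partial[c]$.

Define $F^\eps$ from $c^\eps$ in the same way. The values of $F^\eps$ are integrals along paths, so $\delta F^\eps\to\delta F$. Each $\delta F^\eps$ represents the zero class and thus vanishes on $z$. Hence so does $\delta F$.
\end{proof}

Now let $\tau$ be a compact oriented interval, which will be a transversal. A \emph{chord} is a pair $(q,r)$ of points of $\tau$ with $q<r$. Two chords are \emph{linked} if their endpoints strictly alternate. The chord $(q,r)$ is \emph{nested} in $(q',r')$ if $[q,r]\subset[q',r']$. A \emph{lamination} is a closed set of pairwise unlinked chords.

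\begin{defn}
The \emph{forward fan} at $q$ is the lamination of all chords $(q,\cdot\,)$. The \emph{backward fan} at $r$ is the lamination of all chords $(\,\cdot,r)$.
\end{defn}

Each fan is totally ordered by nesting, and each chord lies in exactly one fan of each kind.

\section{The Size of a Chord and the Apex Lamination}
\label{sec:size}

A \emph{double chart} on $\tau$ is a pair $(x,y)$ of continuous strictly increasing functions $\tau\to\RR$. The homeomorphism $y\circ x^{-1}$ is arbitrary. We use $(x(q),y(r))$ as coordinates of the chord $(q,r)$, and write $\partial_x$, $\partial_y$ and $dx\,dy$ accordingly. For $q<u<r$ we put
\[
a=x(u)-x(q),\qquad b=y(r)-y(u).
\]

\begin{defn}
The \emph{size} of the chord $(q,r)$ is
\[
k(q,r)=\max_{q<u<r}\ \bigl(x(u)-x(q)\bigr)\bigl(y(r)-y(u)\bigr).
\]
A point $u$ at which the maximum is attained is an \emph{apex} of the chord. We also define a function and a measure on the space of chords by
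\[
\Phi=\log k,\qquad \omega=\frac{dx\,dy}{k}.
\]
\end{defn}

\begin{rmk}
The hyperbola $(X-x(q))(y(r)-Y)=k(q,r)$ is the graph of a M\"obius map. One of its branches touches the graph of $y\circ x^{-1}$ at the apexes, without crossing it. If $x=y$, then $k=(x(r)-x(q))^2/4$, and $\omega$ is four times the Liouville measure.
\end{rmk}

\begin{lem}
\label{lem:size}
The size has the following properties.
\begin{itemize}
\item[(1)] It is positive, Lipschitz in the coordinates $(x(q),y(r))$, and strictly increasing under nesting. A sequence of chords has sizes tending to $0$ if and only if it has lengths tending to $0$.
\item[(2)] At almost every chord, and for any apex $u$ of that chord,
\[
\partial_y\Phi=\frac1b,\qquad \partial_x\Phi=-\frac1a .
\]
\end{itemize}
\end{lem}

\begin{proof}
We have $k=\max_{u\in\tau}(x(u)-x(q))_+(y(r)-y(u))_+$. This is a maximum of uniformly Lipschitz functions on the compact set $\{q\le r\}$, and it vanishes exactly where $q=r$. If we enlarge a chord and keep its apex $u$ fixed, the product $ab$ strictly increases. This gives (1).

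Consider a chord at which $k$ is differentiable, and fix an apex $u$. The function $\Phi-\log a-\log b$ is non-negative on nearby chords and vanishes at the given one. So its derivative vanishes there, which is (2).
\end{proof}

Thus $dy/b$ telescopes along forward fans, and $dx/a$ telescopes along backward fans. The apex itself may jump as the chord moves, but it does so in an orderly way.

\begin{lem}[Apexes do not cross]
\label{lem:apex}
Let $(q,r)$ and $(q',r')$ be chords of the same size $\kappa$, with apexes $u$ and $u'$. If $q<q'$, then $r<r'$ and $u\le u'$.
\end{lem}

\begin{proof}
Neither chord is nested in the other, so $r<r'$. Suppose that $u'<u$. Then $q<q'<u'<u<r<r'$. Identify $\tau$ with $x(\tau)$. Comparing $u'$ with the apex $u$ of the first chord, and $u$ with the apex $u'$ of the second, we get
\[
\frac{\kappa}{u'-q'}-\frac{\kappa}{u-q'}\ \le\ y(u)-y(u')\ \le\ \frac{\kappa}{u'-q}-\frac{\kappa}{u-q}.
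\]
But the right side equals $\kappa(u-u')/\bigl((u'-q)(u-q)\bigr)$, which is strictly increasing in $q$. This is a contradiction.
\end{proof}

In particular, joining the first and last apex of each chord of size $\kappa$, when they differ, gives pairwise unlinked chords. We call their closure the \emph{apex lamination}. The next lemma is the analytic consequence of this absence of crossings. For continuous $f$, which is all that the $C^2$ case requires, it is immediate.

\begin{lem}
\label{lem:average}
Let $f\in L^1(\RR)$. Given an interval $E$ and a non-decreasing function $u\colon E\to\RR$ with $0<u(q)-q\le\ell$, put
\[
Rf(q)=\frac{1}{(u(q)-q)^2}\int_q^{u(q)}(u(q)-v)\,f(v)\,dv .
\]
Then $\int_E|Rf-\tfrac12f|\to0$ as $\ell\to0$, uniformly in $E$ and $u$.
\end{lem}

\begin{proof}
For continuous $f$ with compact support this follows from uniform continuity. Such functions are dense in $L^1$, so it suffices to show that $\int_E|Rf|\le2\|f\|_1$. By Fubini's theorem, it is enough to prove that for each $v$,
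\[
\int_{q\in E,\ q<v}\frac{(u(q)-v)_+}{(u(q)-q)^2}\,dq\ \le\ 2 .
\]
Put $z=v-q>0$ and $w(z)=(u(q)-v)_+$. The integrand is $w/(w+z)^2$, and $w$ is non-increasing. Let $z_0=\sup_z\min(z,w(z))$. If $z_0=0$, then $w=0$ and there is nothing to prove. Otherwise $w(z)\ge z_0$ for $z<z_0$, and $w(z)\le z_0$ for $z>z_0$. The integrand is at most $1/z_0$ in the first range and at most $z_0/z^2$ in the second. Each range contributes at most $1$.
\end{proof}

\section{Comparison of Double Charts}
\label{sec:compare}

Double charts $(x_i,y_i)$ and $(x_j,y_j)$ on $\tau$ are \emph{compatible} if $x_j\circ x_i^{-1}$ and $y_j\circ y_i^{-1}$ are $\Cac$ diffeomorphisms. As before, we write $L_{ij}=\log(dx_j/dx_i)$ and $\tL_{ij}=\log(dy_j/dy_i)$. These are continuous functions on $\tau$. Each double chart has its own $k_j$, $\Phi_j$ and $\omega_j$. Let $\chi^\eps_j$ be the indicator function of the set of chords with $k_j<\eps$.

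\begin{prop}
\label{prop:main}
Take three compatible double charts on $\tau$, indexed by $0,1,2$, and a compact interval $I$ in the interior of $\tau$. Then
\[
\lim_{\eps\to0}\ \int_{\{q\in I\}}(\chi_2^\eps-\chi_1^\eps)\,(\omega_1-\omega_0)
=\frac12\int_I(L_{12}+\tL_{12})\,d(L_{01}-\tL_{01}).
\]
\end{prop}

\begin{proof}
We work in the coordinates $x=x_0$ and $y=y_0$, and write $x_1=s(x)$ and $y_1=t(y)$. We abbreviate $s'(x(q))$ to $s'(q)$ and $t'(y(r))$ to $t'(r)$, and similarly for other functions of $x$ or $y$. Put
\[
n=s''/s',\qquad \tilde n=t''/t',\qquad A=L_{12}+\tL_{12},\qquad w^\pm=\max(\mp A,0).
\]
Thus $dL_{01}=n\,dx$, $\,d\tL_{01}=\tilde n\,dy$ and $w^+-w^-=-A$.

Among the chords with $q\in I$, the function $\chi^\eps_2-\chi^\eps_1$ equals $\pm1$ on the sets
\[
S^+=\{q\in I,\ k_2<\eps\le k_1\},\qquad S^-=\{q\in I,\ k_1<\eps\le k_2\},
\]
and vanishes elsewhere. So it suffices to prove that
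\begin{equation}
\label{eq:goal}
\int_{S^\pm}(\omega_1-\omega_0)\ \longrightarrow\ -\frac12\int_I w^\pm\,d(L_{01}-\tL_{01}).
\end{equation}
By Lemma~\ref{lem:size}, the lengths of the chords in $S^\pm$ tend to $0$ uniformly with $\eps$. All terms $o(1)$ below are uniform over the chords considered.

\medskip
\noindent\emph{Step 1: integration along fans.}
By the mean value theorem, for a short chord and any $u$ in it, the products $ab$ computed in charts $i$ and $j$ have ratio $\exp\bigl((L_{ij}+\tL_{ij})(q)+o(1)\bigr)$. Taking maxima gives
\begin{equation}
\label{eq:phi}
\Phi_j-\Phi_i=(L_{ij}+\tL_{ij})(q)+o(1).
\end{equation}
In particular, there is a constant $C$ such that $|\Phi_j-\log\eps|\le C$ on $S^\pm$ for all $j$ and all small $\eps$.

Fix $q\in I$. Along the forward fan at $q$, the sizes $k_1$ and $k_2$ increase strictly and take the value $\eps$ at points $r_1$ and $r_2$. The fan meets $S^+$ in $[r_1,r_2)$ and $S^-$ in $[r_2,r_1)$, at least one of which is empty. By \eqref{eq:phi},
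\[
\Phi_1(q,r_2)-\Phi_1(q,r_1)=\Phi_1(q,r_2)-\Phi_2(q,r_2)=-A(q)+o(1).
\]
So $\Phi_1$ increases by $w^\pm(q)+o(1)$ across the part of the fan in $S^\pm$. By \eqref{eq:phi} again, the same is true of $\Phi_0$.

In the same way, $\Phi_0$ and $\Phi_1$ decrease by $w^\pm(r)+o(1)$ across the part in $S^\pm$ of the backward fan at $r\in I$, and this part is empty for $r\notin I$. The only exceptions are the points $r$ within $o(1)$ of the ends of $I$, where the condition $q\in I$ interferes. For those the decrease is at most $2C$. Since $n$ and $\tilde n$ are integrable, Fubini's theorem gives, for $j=0,1$,
\begin{equation}
\label{eq:fans}
\begin{aligned}
\iint_{S^\pm}n(q)\,\partial_y\Phi_j\,dx\,dy&\longrightarrow\int_Iw^\pm\,dL_{01},\\
\iint_{S^\pm}\tilde n(r)\,|\partial_x\Phi_j|\,dx\,dy&\longrightarrow\int_Iw^\pm\,d\tL_{01}.
\end{aligned}
\end{equation}
The corresponding integrals with $|n|$ and $|\tilde n|$ stay bounded.

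\medskip
\noindent\emph{Step 2: bounds from above and below.}
For $q<u<r$, let $a,b$ be computed in chart $0$, and put
\[
\hat a=\frac{x_1(u)-x_1(q)}{s'(q)},\qquad \hat b=\frac{y_1(r)-y_1(u)}{t'(r)} .
\]
Then $\hat a=(1+o(1))a$ and $\hat b=(1+o(1))b$. By the definition of the measures,
\[
\omega_1-\omega_0=D\,dx\,dy,\qquad\text{where}\quad D=\min_u\frac1{\hat a\hat b}-\min_u\frac1{ab}.
\]
Let $u_j$ be the first apex of $(q,r)$ in chart $j$. The two minima are attained at $u_1$ and $u_0$ respectively. Therefore
\begin{equation}
\label{eq:sandwich}
G(u_1)\le D\le G(u_0),
\end{equation}
where
\[
G(u)=\frac1{\hat a\hat b}-\frac1{ab}
=-\frac{\hat a-a}{a\hat a}\cdot\frac1{\hat b}+\frac{b-\hat b}{b\hat b}\cdot\frac1a .
\]
Taylor's formula gives $\hat a-a=a^2P$ and $b-\hat b=b^2\widetilde P$, with
\[
P=\frac1{s'(q)\,a^2}\int_{x(q)}^{x(u)}(x(u)-v)\,s''(v)\,dv,\qquad
\widetilde P=\frac1{t'(r)\,b^2}\int_{y(u)}^{y(r)}(v-y(u))\,t''(v)\,dv .
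\]
Write $P_j$ and $\widetilde P_j$ for the values at $u=u_j$. By Lemma~\ref{lem:size}(2), at almost every chord the pair $(|\partial_x\Phi_0|,\partial_y\Phi_0)$ equals $(1/a,1/b)$ evaluated at $u_0$. By the same lemma and the chain rule, $(|\partial_x\Phi_1|,\partial_y\Phi_1)$ equals $(1/\hat a,1/\hat b)$ evaluated at $u_1$. Hence, for $j=0,1$ and almost everywhere on $S^\pm$,
\begin{equation}
\label{eq:G}
G(u_j)=-(1+o(1))\,P_j\,\partial_y\Phi_j+(1+o(1))\,\widetilde P_j\,|\partial_x\Phi_j| .
\end{equation}

\medskip
\noindent\emph{Step 3: the two bounds have the same limit.}
We claim that
\begin{equation}
\label{eq:error}
\begin{aligned}
\iint_{S^\pm}\bigl|P_j-\tfrac12n(q)\bigr|\,\partial_y\Phi_j\,dx\,dy&\longrightarrow0,\\
\iint_{S^\pm}\bigl|\widetilde P_j-\tfrac12\tilde n(r)\bigr|\,|\partial_x\Phi_j|\,dx\,dy&\longrightarrow0 .
\end{aligned}
\end{equation}
In the first integral, use $\varphi=\Phi_j$ as the coordinate on each forward fan. The integral is then at most
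\[
\int_{\log\eps-C}^{\log\eps+C}\ \int_I\bigl|P_j-\tfrac12n(q)\bigr|\,dx(q)\,d\varphi .
\]
For fixed $\varphi$, the apex $u_j$ is a non-decreasing function of $q$ by Lemma~\ref{lem:apex}. In the notation of Lemma~\ref{lem:average}, applied in the coordinate $x$, we have
\[
P_j-\tfrac12n=\frac{R(s'')-\tfrac12s''}{s'} .
\]
So the inner integral tends to $0$, uniformly in $\varphi$.

For the second integral, use $\Phi_j$ as the coordinate on backward fans, with $r$ ranging over a slightly larger interval than $I$. For fixed $\varphi$, Lemma~\ref{lem:apex} shows that $u_j$ is a non-decreasing function of $r$. Now apply Lemma~\ref{lem:average} to $t''$ in the coordinate $-y$. This proves \eqref{eq:error}.

By \eqref{eq:fans}, \eqref{eq:G} and \eqref{eq:error}, the integral of $G(u_j)$ over $S^\pm$ tends to the right side of \eqref{eq:goal} for both $j=0$ and $j=1$. By \eqref{eq:sandwich}, so does the integral of $D$.
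\end{proof}

\section{Conjugate Foliations have the Same Class}
\label{sec:proof}

The left side of Proposition~\ref{prop:main} is a product of two \v{C}ech coboundaries. This observation is all that remains.

\begin{thm}
\label{thm:twoatlases}
Any two transversely $\Cac$ atlases for the same topological foliation of $M$ have the same Godbillon--Vey class.
\end{thm}

\begin{proof}
The class is natural under coverings, and a double covering induces an injection on real cohomology. So we may assume that the foliation is co-oriented. Changing the sign of a transverse coordinate does not affect $L$ or $\tL$, so we may take all $x_\alpha$ and $y_\alpha$ to be increasing. On each small transversal, the pairs $(x_\alpha,y_\alpha)$ defined there are then compatible double charts.

Let $c$ be the cocycle of Lemma~\ref{lem:squares}. We must show that $\partial[c]$ vanishes on each $3$-cycle. Cover the support of a given cycle by finitely many open sets $V_\alpha$, each with compact closure in the corresponding $U_\alpha$.

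For small $\eps$ we define a section $\psi^\eps_{\alpha\beta}$ of $\cD$ over $V_\alpha\cap V_\beta$. Cover the compact set $\overline{V_\alpha}\cap\overline{V_\beta}$ by finitely many flow boxes, each with compact closure in a larger flow box contained in $U_\alpha\cap U_\beta$. On the transversal of a smaller box, consider the measure
\[
\psi^\eps_{\alpha\beta}(I)=\int_{\{q\in I\}}(\chi^\eps_\beta-\chi^\eps_\alpha)\,\omega_\alpha ,
\]
where the chords are taken in the transversal of the larger box. Where the integrand is non-zero, both sizes are comparable to $\eps$. Hence this measure is finite and has no atoms. Moreover, the chords which contribute become uniformly short as $\eps\to0$. So for small $\eps$ the measures obtained from different boxes agree on their overlaps, and they define a section of $\cD$.

On a triple intersection, again for small $\eps$, we have
\[
(\chi^\eps_\gamma-\chi^\eps_\beta)\,\omega_\beta-(\chi^\eps_\gamma-\chi^\eps_\alpha)\,\omega_\alpha+(\chi^\eps_\beta-\chi^\eps_\alpha)\,\omega_\alpha
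=(\chi^\eps_\gamma-\chi^\eps_\beta)(\omega_\beta-\omega_\alpha).
\]
Proposition~\ref{prop:main} therefore says that
\[
2\,(\delta\psi^\eps)_{\alpha\beta\gamma}(I)\ \longrightarrow\ c_{\alpha\beta\gamma}(I)
\]
for every compact transverse interval $I$ in a flow box contained in $V_\alpha\cap V_\beta\cap V_\gamma$. The integral along a path is a finite signed sum of the measures of such intervals. So Lemma~\ref{lem:limit} applies with $c^\eps=2\,\delta\psi^\eps$, and $\partial[c]$ vanishes on the cycle. By Lemma~\ref{lem:squares}, $\GV_x=\GV_y$.
\end{proof}

\begin{cor}[Main Theorem]
If a homeomorphism $h$ conjugates two transversely $\Cac$ foliations $\cF$ and $\cF'$, then $h^*\GV(\cF')=\GV(\cF)$.
\end{cor}

\begin{proof}
Pull back the atlas of $\cF'$ by $h$. This is a second transversely $\Cac$ atlas for the topological foliation $\cF$, and its class is $h^*\GV(\cF')$. Apply Theorem~\ref{thm:twoatlases}.
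\end{proof}

\begin{cor}
\label{cor:circle}
Let $G$ act on $S^1$ in two ways by orientation-preserving $C^2$ diffeomorphisms. If the actions are conjugate by an orientation-preserving homeomorphism, then they have the same Bott--Thurston class.
\end{cor}

\begin{proof}
Every class in $H_2(G;\ZZ)$ is represented by a homomorphism from the fundamental group of a closed oriented surface to $G$. The two actions give two foliated circle bundles over this surface. The conjugacy gives an orientation-preserving homeomorphism between them which takes leaves to leaves, so their Godbillon--Vey numbers are equal. By the formula of Bott and Thurston \cite{Bott,Ghys89}, the Godbillon--Vey number of such a bundle is a universal non-zero multiple of the value of the Bott--Thurston class on the surface.
\end{proof}

\begin{cor}
For minimal actions of a group on $S^1$ by orientation-preserving $C^2$ diffeomorphisms, the integral bounded Euler class determines the Bott--Thurston class.
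\end{cor}

\begin{proof}
By a theorem of Ghys (see \cite{Ghys01}), two minimal actions with the same integral bounded Euler class are conjugate by an orientation-preserving homeomorphism. Now use Corollary~\ref{cor:circle}.
\end{proof}

\begin{rmk}
The hypothesis $\Cac$ in the Main Theorem cannot be replaced by $C^{1+\alpha}$ for any $\alpha\in(1/2,1)$, in view of the examples in \cite{HK}. These are weak stable foliations of geodesic flows on a surface with varying metrics of negative curvature.
\end{rmk}

\section{Future Directions}
\label{sec:future}

Our proof compares two smooth structures on one topological foliation. It does not compute the class without choosing one of them.

\begin{ques}
Is there a formula for $\GV(\cF)$ which involves only the topological foliation? For a minimal action on the circle, how is the Bott--Thurston class read off from the bounded Euler class?
\end{ques}

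We used that $h$ is a homeomorphism to know that chords of small size are short in both coordinates. This fails for a semi-conjugacy, whose collapsed intervals form an invariant lamination.

\begin{ques}
Can the difference between the Bott--Thurston classes of two semi-conjugate $C^2$ actions be expressed through the stabilizers of the leaves of this lamination?
\end{ques}

Finally, chords and fans depend on the order of the transversal.

\begin{ques}
Is the Godbillon--Vey class a topological invariant in higher codimension, at least for transversely conformal foliations?
\end{ques}

\end{document}
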